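\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbf{T}}
\newcommand{\hT}{\widehat{\mathbf{T}}}
\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Eff}{\mathrm{Eff}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ka}{\mathcal A}
\newcommand{\kb}{\mathcal B}
\newcommand{\kc}{\mathcal C}
\newcommand{\ke}{\mathcal E}
\newcommand{\kn}{\mathcal N}
\newcommand{\ko}{\mathcal O}
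\newcommand{\kp}{\mathcal P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}

\begin{document}
\title{Recognizing K3 surfaces by their stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Bridgeland, the stability manifold of a projective K3 or abelian surface has a component lying over the domain of positive planes in a lattice of signature $(2,n)$. We prove the converse. A proper Calabi--Yau dg category of dimension two with this property, not assumed to be finitely generated, is automatically smooth. If the lattice is isotropic, for instance if $n\geq3$, it is the derived category of a twisted K3 or abelian surface.
\end{abstract}

\maketitle

\section{Introduction}

In a K3 category $\T$ the graded spaces $\Hom^*(E,F)$ are finite-dimensional and Serre duality takes the form $\Hom(E,F)\cong\Hom(F,E[2])^*$. We work over $\CC$ and assume that the category and its duality come from a dg category (Definition \ref{def:K3}).

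These axioms are very weak. They hold for the derived category $\Db(S,\alpha)$ of a twisted projective K3 or abelian surface, for non-projective K3 surfaces, for nilpotent modules over derived preprojective algebras, and for all thick subcategories of these. A K3 category need not have a generator, and its objects need not move in families, however large their spaces of self-extensions are.

Huybrechts, Macr\`i and Stellari \cite{HMS} showed that stability conditions can nevertheless be studied in this generality. Their two main examples behave quite differently. For a twisted projective surface the numerical Grothendieck group $\kn(\T)$ has signature $(2,n)$, and Bridgeland's theorem \cite{B} carries over: one component of $\Stab(\T)$ covers an open subset of
\[
P(\T):=\{\Omega\in\kn(\T)\otimes\CC\mid \mathrm{Re}\,\Omega,\ \mathrm{Im}\,\Omega\text{ span a positive plane}\}.
\]
For a K3 surface with trivial Picard group there are no positive planes, and there are hearts of finite length.

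Much later work concerns the topology of $\Stab(\T)$ for a given surface, see e.g.\ \cite{BB}. Here we ask which K3 categories have a stability manifold of the kind found by Bridgeland. In rank at least five the answer is that there are no further examples.

\medskip

\noindent{\bf Theorem 1.} \emph{Let $\T$ be a K3 category such that $\kn(\T)$ has signature $(2,n)$. Suppose that the period map sends a connected component of $\Stab(\T)$ into $P(\T)$. Then $\T$ is smooth.}

\emph{If moreover $\kn(\T)$ contains a non-zero isotropic vector, which is always the case for $n\geq3$, then $\T\cong\Db(S,\alpha)$ for a projective K3 or abelian surface $S$ and a class $\alpha\in\mathrm{Br}(S)$. (Theorem \ref{thm:main})}

\medskip

Smooth means that the diagonal bimodule is perfect. In particular, $\T$ has a generator and is saturated. By \cite{B} and \cite[Sect.\ 3.1]{HMS} all categories $\Db(S,\alpha)$ satisfy the hypotheses, so the theorem characterizes them. It also shows that $n\leq20$. For example, no K3 category realizes Bridgeland's picture for the even unimodular lattice of signature $(2,26)$. In terms of mirror symmetry, a split-closed Fukaya category that is a K3 category with such a stability manifold, of dimension at least five, has a projective mirror surface.

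Neither hypothesis can be dropped. The K3 category of a very general cubic fourfold satisfies the first one with $n=0$, see \cite{BL}, and is not the derived category of a twisted surface. A single period in $P(\T)$ does not suffice either. For the quiver with two vertices, two loops at each of them and one arrow between them, the nilpotent preprojective modules generate a non-smooth K3 category with positive definite $\kn(\T)$. We do not classify the anisotropic cases, which have rank at most four.

Smoothness follows from a criterion that involves only finitely many objects. Here is its simplest form.

\medskip

\noindent{\bf Theorem 2.} \emph{Let $\sigma$ be a stability condition on a K3 category $\T$ whose period spans a positive plane $\Pi$. Suppose there are three stable objects with phases $\psi_1<\psi_2<\psi_3<\psi_1+1$ whose classes $v_i$ lie in $\Pi$ and satisfy
\[
\langle v_1,v_2\rangle>0,\qquad\langle v_2,v_3\rangle>0,\qquad\langle v_3,-v_1\rangle>0.
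\]
Then $\T$ is smooth, and the $\sigma$-semistable objects of each class and phase have a proper good moduli space. (Theorem \ref{thm:smooth}, Remark \ref{rem:three})}

\medskip

The closest earlier result I know is in dimension one. Van Roosmalen \cite{vR} proved that a connected Ext-finite abelian $1$-Calabi--Yau category is derived equivalent to the finite-dimensional $\CC[[t]]$-modules or to the coherent sheaves on an elliptic curve. In dimension two, the reconstruction of a surface from a compact moduli space goes back to Mukai \cite{Mu} and Bridgeland \cite{B3}, and was applied to cubic fourfolds in \cite{BL}. There the category is smooth from the start, and stable objects are obtained by deforming it to a known surface. Neither is available to us, so that both the families and the semi-rigid objects have to be constructed inside $\T$.

Several tools are borrowed. Section \ref{sect:scalars} adapts the constant families of $t$-structures of Abramovich and Polishchuk \cite{AP}. We use Davison's formality theorem \cite{Da}, Markman's formula for the diagonal \cite{Ma}, and the moduli spaces of Halpern-Leistner and Robotis \cite{HR}. Deducing smoothness from a factorization of the identity through a perfect bimodule is an idea from the theory of Fukaya categories, see \cite{Ga}.

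\medskip

The paper is organized as follows. In Section \ref{sect:eff} we show that the hypothesis of Theorem 1 produces semistable objects on every rational ray of positive square, and extract from them what we call an ample chain. In Section \ref{sect:alg} an ample chain is used to prove that formal deformations of stable objects are algebraic. Section \ref{sect:smooth} deduces smoothness from the Chern classes of the resulting families. The same computation gives a lower bound for the ranks of certain vector bundles, which in Section \ref{sect:points} forces the existence of semi-rigid stable objects.

\section{K3 categories: Effective classes and ample chains}\label{sect:eff}

This section deals with individual objects and their numerical classes. No families occur yet.

\subsection{Stability conditions, walls}

\begin{definition}\label{def:K3}
A \emph{K3 category} is a small, idempotent complete, pretriangulated dg category $\T$ over $\CC$ with $\dim\Hom^*(E,F)<\infty$ for all $E,F$, endowed with a right Calabi--Yau structure of dimension two. The latter is a trace on the cyclic homology of $\T$ for which all pairings $\Hom^i(E,F)\otimes\Hom^{2-i}(F,E)\to\CC$ are perfect.
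\end{definition}

We write $\hom^i$ for the dimension of $\Hom^i$. Let $\kn=\kn(\T)$ be the quotient of $K(\T)$ by the radical of the Euler form. We assume that it has finite rank. The class of $E$ is $v(E)$, and $\langle v(E),v(F)\rangle:=-\chi(E,F)$. A \emph{root} is a class of square $-2$.

Stability conditions $\sigma=(Z,\kp)$ are numerical and have the support property, i.e.\ $|Z(E)|\geq c\|v(E)\|$ for all stable $E$ and some $c>0$. The period $\pi(\sigma)\in\kn\otimes\CC$ is defined by $Z=\langle\pi(\sigma),-\rangle$. The mass $m(E)$ is the sum of the $|Z(A)|$ over the semistable factors $A$ of $E$. It is subadditive in distinguished triangles \cite[Prop.\ 3.3]{Ik}. For semistable $E$ and $F$, Serre duality gives
\begin{equation}\label{eq:range}
\Hom^i(E,F)\neq0\quad\Longrightarrow\quad 0\leq\phi(F)+i-\phi(E)\leq2.
\end{equation}
A stable object has $\hom^1(E,E)=v(E)^2+2$, and this number is even.

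\begin{lem}\label{lem:formal}
{\rm i)} Let $E_1,\dots,E_k$ be stable of the same phase. Their extension closure has an exact contravariant autoequivalence fixing each $E_i$.

{\rm ii)} A stable object $E$ with $\hom^1(E,E)=2m$ has a formal deformation over $\CC[[t_1,\dots,t_{2m}]]$ with bijective Kodaira--Spencer map. If $m>0$, there are iterated self-extensions of $E$ of any length with a unique maximal subobject.
\end{lem}

\begin{proof}
The full dg subcategory on the $E_i$ is formal \cite[Sect.\ 4]{Da}. (The theorem is stated there for left Calabi--Yau categories and proved for the right Calabi--Yau structure induced on the $E_i$.) So the extension closure consists of the nilpotent solutions of the quadratic Maurer--Cartan equation, which are the nilpotent modules over a preprojective algebra. Such an algebra has an anti-automorphism fixing the vertices, whence i). For a single object it is $\CC\langle x_1,y_1,\dots,x_m,y_m\rangle/(\sum[x_i,y_i])$. Its quotients $\CC[x_i,y_i]$ and $\CC[x_1]/(x_1^l)$ give ii).
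\end{proof}

Fix a connected component $\Sigma\subset\Stab(\T)$. We call $\sigma\in\Sigma$ \emph{generic} if $Z$ maps any two linearly independent classes to $\RR$-linearly independent numbers. Generic stability conditions are dense. For surfaces the next lemma is a weak form of Toda's invariance theorem \cite{To}.

\begin{lem}\label{lem:eff}
The set $\Eff\subset\kn$ of classes of non-zero $\sigma$-semistable objects is the same for all generic $\sigma\in\Sigma$. For arbitrary $\sigma\in\Sigma$, each class in $\Eff$ is represented by a $\sigma$-semistable object, and the class of each $\sigma$-stable object lies in $\Eff$.
\end{lem}

\begin{proof}
The walls for a class $v$ are locally finite, see \cite[Sect.\ 9]{B} and \cite[Prop.\ 3.3]{BM}. It thus suffices to compare $\sigma_+$ and $\sigma_-$ on the two sides of a very general point $\sigma_0$ of a wall. The classes $u$ with $Z_0(u)\in\RR Z_0(v)$ form a lattice of rank two. On it the linear forms $\vartheta_\pm=\mathrm{Im}(Z_\pm/Z_\pm(v))$ are negative multiples of each other.

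An object of class $v$ is $\sigma_\pm$-semistable if and only if it lies in some $\kp_0(\phi)$ and $\vartheta_\pm\leq0$ on all its subobjects there. Apply Lemma \ref{lem:formal}, i) to its Jordan--H\"older factors. The duality preserves classes and exchanges subobjects with quotients, so it exchanges the two notions of semistability. The remaining assertions hold because semistability is closed and stability is open.
\end{proof}

Let $\kc=-\kc$ be the closure of $\RR_{>0}\cdot\Eff$ in $\kn\otimes\RR$. Each ray meeting $\Eff$ contains the class of a stable object. Hence a vector in $\kc$ has non-negative square or is a multiple of a root.

Along a compact path of central charges with $\ker(Z)\cap\kc=0$ one has $|Z(v)|\geq c\|v\|$ on $\Eff$ with a uniform constant. By Lemma \ref{lem:eff} and Bridgeland's deformation theorem \cite[Thm.\ 7.1]{B2}, \emph{any such path starting in $\pi(\Sigma)$ lifts to $\Sigma$}.

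\subsection{Classes of positive square}\label{sect:positive}

In this subsection $\kn$ has signature $(2,n)$ and $\pi(\Sigma)\subset P(\T)$. Let $P^+$ be the component of $P(\T)$ containing $\pi(\Sigma)$, and let $P_0^+\subset P^+$ be the complement of the hyperplanes orthogonal to roots. It is connected and dense, so path lifting gives $P_0^+\subset\pi(\Sigma)$.

\begin{lem}\label{lem:null}
The cone $\kc$ contains all isotropic vectors of $\kn\otimes\RR$. If $n=0$, then $\kc=\kn\otimes\RR$.
\end{lem}

\begin{proof}
Suppose $u\notin\kc$ is isotropic. Choose a very general $y\in u^\perp$ with $y^2>0$ and put $\Omega=u+iy$. The kernel of $\langle\Omega,-\rangle$ on $\kn\otimes\RR$ is negative semidefinite with radical $\RR u$ and contains no root. So it meets $\kc$ only in $0$, and the same holds for all periods in a ball around $\Omega$. After replacing $y$ by $-y$ if necessary, $\Omega$ lies on the boundary of $P^+$. Then the ball meets $P_0^+$, and path lifting gives $\Omega\in\pi(\Sigma)$. But $\Omega\notin P(\T)$. If $n=0$ and $u\notin\kc$, use a non-zero real vector $\Omega\in u^\perp$ in the same way.
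\end{proof}

\begin{prop}\label{prop:positive}
Every $x\in\kn$ with $x^2>0$ has a positive multiple in $\Eff$.
\end{prop}

\begin{proof}
Let $\Pi$ be a very general positive plane containing $x$. There is a $\sigma_0\in\Sigma$ whose period is given by an orthonormal basis of $\Pi$ and for which $Z_0(x)>0$. Then
\[
\langle x,u\rangle=Z_0(x)\,\mathrm{Re}\,Z_0(u)\qquad\text{and}\qquad u^2\leq|Z_0(u)|^2
\]
for all $u$. By the support property, there is a small $\varepsilon>0$ such that for all $\sigma$ close to $\sigma_0$ and all $u\in\Eff$ with $|\arg Z(u)|\leq\varepsilon$ one has
\begin{equation}\label{eq:close}
\langle x,u\rangle\geq\tfrac9{10}|Z(x)|\,|Z(u)|\qquad\text{and}\qquad u^2\leq\tfrac{11}{10}|Z(u)|^2.
\end{equation}

If $n>0$, the isotropic vectors $p+z$, with $p\in\Pi$ close to $x$ and $z\in\Pi^\perp$, span a convex cone containing $x$ in its interior. So by Lemma \ref{lem:null}, for any $n$, the vector $x$ lies in the interior of a cone spanned by finitely many $u\in\Eff$ with $|\arg Z_0(u)|<\varepsilon$. Choose a generic $\sigma$ close to $\sigma_0$. After replacing $x$ by a multiple, we can write
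\[
x=u_1+\dots+u_k,\qquad u_i\in\Eff,\quad|\arg Z(u_i)|\leq\varepsilon.
\]
By the support property there are only finitely many such expressions. Take one for which $\sum|Z(u_i)|$ is minimal. Forming direct sums, we may assume that the $u_i$ are represented by semistable objects $F_i$ with distinct phases $\phi_i$ close to $0$.

We claim that $\langle u_i,u_j\rangle\leq0$ whenever $\phi_i<\phi_j$. Otherwise (\ref{eq:range}) yields a non-split triangle $F_i\to F\to F_j$. The semistable factors of $F$ have phases in $[\phi_i,\phi_j]$, so $m(F)\leq|Z(u_i)|+|Z(u_j)|$. Equality holds only if no phases other than $\phi_i$ and $\phi_j$ occur. In that case the first factor $A$ has $Z(A)=Z(F_j)$, and $A\to F_j$ is injective in $\kp(\phi_j)$ because $\Hom(\kp(\phi_j),F_i)=0$. This would split the triangle. So the inequality is strict, which contradicts minimality.

It follows that $\langle x,u_i\rangle\leq u_i^2$, and (\ref{eq:close}) gives $|Z(u_i)|\geq\frac9{11}|Z(x)|$ for each $i$. On the other hand $\sum|Z(u_i)|\leq|Z(x)|/\cos\varepsilon$. Hence $k=1$.
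\end{proof}

\subsection{Ample chains}

We return to an arbitrary K3 category. Let $\sigma$ be a stability condition with $Z(\kn)\subset\QQ(i)$. A number $a\in\RR$ is a \emph{rational phase} if $e^{i\pi a}$ is a real multiple of an element of $\QQ(i)$. Then $\mathrm{Im}(e^{-i\pi a}Z)$ has discrete image and the heart $\kp(a-1,a]$ is noetherian \cite[Prop.\ 5.0.1]{AP}. The phase of any semistable object is rational in this sense.

\begin{definition}\label{def:chain}
An \emph{ample chain} for $\sigma$ is a sequence of stable objects $(G_j)_{j\in\ZZ}$ with strictly increasing phases $\psi_j$ and with $G_{j+k}=G_j[1]$ for some $k$, subject to the following condition. There are $c>0$ and numbers $\psi_j-1<a_j<\psi_{j-1}$ such that
\begin{equation}\label{eq:ample}
\langle v(G_j),v(F)\rangle\geq c\,|Z(F)|\qquad\text{for all }F\in\kp[a_j,\psi_j].
\end{equation}
\end{definition}

By increasing the $a_j$, we always arrange that they are rational phases and that $a_j<\psi_{j-1}<a_{j+1}$. Note that $v(G_j)^2>0$.

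\begin{remark}\label{rem:three}
The three objects in Theorem 2 and their shifts form an ample chain. Indeed, $\Pi$ is rational, so $Z(\kn)\subset\QQ(i)$ after acting by $\widetilde{\mathrm{Gl}}{}_2^+(\RR)$. Moreover, $\langle v_j,-\rangle$ is a linear function of $Z$. It is positive on the rays of phases $\psi_{j-1}$ and $\psi_j$, hence on a slightly larger sector.
\end{remark}

\begin{cor}\label{cor:chain}
Under the assumptions of Section \ref{sect:positive}, some $\sigma\in\Sigma$ has an ample chain.
\end{cor}

\begin{proof}
Take $\sigma_0\in\Sigma$ whose period is given by an orthonormal basis of a plane $\Pi$. For $g\in\Pi$ one has $\langle g,u\rangle=\mathrm{Re}(\overline{Z_0(g)}Z_0(u))$. This is at least $\frac12|Z_0(g)||Z_0(u)|$ if the two phases differ by at most $1/3$. Choose rational rays close to the rays in $\Pi$ of phases $\frac14,\frac12,\frac34,1$. By Proposition \ref{prop:positive} they contain classes of stable objects for a generic $\sigma$ close to $\sigma_0$. These objects remain stable after a small deformation that makes $Z$ rational. By the support property they satisfy (\ref{eq:ample}) with $a_j=\psi_j-\frac3{10}$.
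\end{proof}

\emph{From here to the end of Section \ref{sect:smooth} we fix $\sigma$ with an ample chain.}

\begin{remark}\label{rem:connected}
For each stable $F$ there is a $j$ with $\chi(G_j,F)\neq0$, and $\chi(G_j,G_{j-1})\neq0$ for all $j$. So $\T$ has no non-trivial orthogonal decomposition. For the same reason, an element $z\in\HH^0(\T)$ acts on all stable objects by the same scalar $\mu$. Then $z-\mu$ acts nilpotently on every object.
\end{remark}

\begin{prop}\label{prop:mass}
For each $A\in\T$ there is a constant $C$ such that $\hom^0(A,F)\leq C\,m(F)$ for all $F\in\T$.
\end{prop}

\begin{proof}
Let $F$ be stable with phase in $[a_j,a_{j+1})$. We first show that $F$ is an iterated extension of copies of $G_j[-1]$ and of stable objects with phases in $[a_{j+1},\psi_j]$, with total mass at most $C_j\,m(F)$.

Put $r=-\mathrm{Im}(e^{-i\pi\psi_j}Z)$ and $\ell=-\mathrm{Im}(e^{-i\pi a_{j+1}}Z)$. On $[a_j,\psi_j)$ the ratio $\ell/r$ is a strictly decreasing function of the phase, with its zero at $a_{j+1}$. By (\ref{eq:range}) and (\ref{eq:ample}) there is a non-split triangle $F\to F'\to G_j$. A non-zero map from $F'$ to a stable object of phase $\phi(F)$ would split it. So the stable factors $F_i$ of $F'$ have phases in $(\phi(F),\psi_j]$. As $\sum r(F_i)=r(F)$, we get
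\[
\sum\max\{\ell(F_i),0\}<\ell(F).
\]
Now $F$ is an iterated extension of $G_j[-1]$ and the $F_i$. Repeat the construction for each $F_i$ with $\ell(F_i)>0$. Since $\ell$ has discrete image, the process stops after $l$ steps, where $l$ is bounded by a constant times $m(F)$. The remaining stable objects lie in a fixed sector and have total charge $Z(F)+lZ(G_j)$. This proves the first assertion.

It suffices to prove the proposition for stable $F$ with $\phi(F)\geq\phi^-(A)$. Apply the above a bounded number of times. We find that $F$ is an iterated extension of at most $C\,m(F)$ objects from a finite list of shifts of the $G_j$, and of stable objects of phase $>\phi^+(A)+2$. By (\ref{eq:range}), the latter receive no non-zero maps from $A$.
\end{proof}

\section{Algebraization}\label{sect:alg}

A formal deformation of an object of $\T$ is a priori only a module over $\T$. We show that its generic fibre is an object of $\T$ defined over an extension field.

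\subsection{Extension of scalars}\label{sect:scalars}

The ample chain is not used in this subsection. Let $\hT$ be the ind-completion of $\T$, i.e.\ the derived category of dg modules. The truncations with respect to $\kp$ extend to $\hT$ by filtered colimits. For an interval $I$ we denote them by $M\mapsto M_I$, and we use notation like $M_{\leq a}$ and $M_\psi$. Thus $M_I$ is a filtered colimit of objects of $\kp(I)$, and the vanishings given by (\ref{eq:range}) pass to $\Hom^i(F,M_I)$ for $F\in\T$.

For a commutative $\CC$-algebra $R$, let $\hT_R$ be the category of $R$-modules in $\hT$. It inherits the truncations. Its compact objects form the thick subcategory $\T_R$ generated by the $F\otimes R$ with $F\in\T$. If $K$ is a field, $\T_K$ satisfies Serre duality, and its objects and morphisms are defined over finitely generated subfields. Dimensions are then taken over $K$.

Fix a rational phase $a$ and put $\ka=\kp(a-1,a]$. The corresponding heart of $\hT_R$ consists of the $R$-modules in $\mathrm{Ind}(\ka)$. Let $\ka_R$ be its intersection with $\T_R$.

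\begin{lem}\label{lem:coherent}
Let $R$ be a localization of a smooth $\CC$-algebra. Then the $t$-structure restricts to $\T_R$. Its heart $\ka_R$ is noetherian and consists of the quotients of the objects $F\otimes R$, $F\in\ka$.
\end{lem}

\begin{proof}
By Hilbert's basis theorem $F\otimes R$ is noetherian, so compact objects have bounded noetherian cohomology. It remains to show that a quotient $Q$ of $F\otimes R$ is compact. Such a $Q$ is the localization of a quotient over a smooth algebra, so we may assume that $R$ is smooth.

Resolving $Q$ by objects $F_i\otimes R$ gives, for each $l$, a triangle $P\to Q\to Q'[l]$ with $P$ compact and $Q'$ in the heart. Over $\CC$ the object $Q$ is a countable union of objects of $\ka$. Hence $\RHom_\CC(Q,Q')$ lives in degrees $\leq3$, and
\[
\RHom_R(Q,Q')=\RHom_{R\otimes R}(R,\RHom_\CC(Q,Q'))
\]
lives in degrees $\leq3+\dim R$. For large $l$ the object $Q$ is therefore a summand of $P$.
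\end{proof}

It follows that the $t$-structure restricts to $\T_K$ for any field $K$.

Let $O$ be a discrete valuation ring essentially of finite type over $\CC$, with uniformizer $t$. For $P\in\T_O$ we call the special fibre a \emph{specialization} of the generic fibre, and we use the same word for iterates of this operation. For $F\in\T$, specialization preserves $\chi(F,-)$ and does not decrease $\hom^i(F,-)$.

\begin{lem}\label{lem:special}
Let $K/\CC$ be a finitely generated field.

{\rm i)} A non-zero quotient of $F\otimes K$, $F\in\ka$, specializes to a non-zero quotient of $F$.

{\rm ii)} An object of $\T_K$ that specializes to an object of $\ka$ lies in $\ka_K$.
\end{lem}

\begin{proof}
Nakayama's lemma holds in $\ka_O$. Indeed, if $t$ is surjective on $Q\in\ka_O$, it is bijective, as $Q$ is noetherian. Then the finite $O$-modules $\Hom^i(F',Q)$, $F'\in\T$, vanish, so $Q=0$.

For i), choose $O$ with fraction field $K$, take the image of $F\otimes O$ in the given quotient, and reduce it modulo $t$. Then use induction on the transcendence degree. For ii), note that if the special fibre of $P\in\T_O$ lies in the heart, then $t$ is surjective on $H^i(P)$ for $i\neq0$.
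\end{proof}

In particular, an object $Q\in\T_K$, for any field $K$, has a class $v(Q)\in\kn$, determined by $\chi(F,Q)=-\langle v(F),v(Q)\rangle$. We write $Z(Q)$ for $Z(v(Q))$.

\begin{lem}\label{lem:anyfield}
Let $K/\CC$ be any field.

{\rm i)} Every quotient of $F\otimes K$, $F\in\ka$, in the heart of $\hT_K$ is compact.

{\rm ii)} If $P\in\T_K$ and $P_0\in\ka$ satisfy $\hom^i(F,P)\leq\hom^i(F,P_0)$ for all $F\in\T$ and all $i$, then $P\in\ka_K$.
\end{lem}

\begin{proof}
i) The kernel is a directed union of compact subobjects. If it is not compact, we obtain an infinite sequence of proper surjections $F\otimes K\to Q_1\to Q_2\to\cdots$ in $\ka_K$. Normalize $a=1$. By Lemma \ref{lem:special}, each $v(Q_i)-v(Q_{i+1})$ is the class of a non-zero object of $\ka$. So $\mathrm{Im}\,Z(Q_i)$ is eventually constant, and then $\mathrm{Re}\,Z(Q_i)\to+\infty$. But $v(Q_i)$ is the class of a quotient of $F$, whose phase is at least $\phi^-(F)>0$. This is a contradiction.

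ii) We may assume that $K$ is finitely generated. Testing with $F\in\ka$ shows that $P$ has no cohomology in negative degrees. Suppose that its top cohomology $Q=H^d(P)\neq0$ has degree $d>0$. Specialize $Q$ to $Q_0\in\ka$, and choose a rational phase $b$ slightly larger than $a-1$ such that $P_0,Q_0\in\kb:=\kp[b,b+1)$.

Lemmas \ref{lem:coherent} and \ref{lem:special} apply to the heart $\kb^{\rm op}$ of $\T^{\rm op}$. They give a second $t$-structure on $\T_K$, whose heart contains $Q$. An object $P'$ lies in degrees $\leq0$ for it if and only if $\Hom^i(P',F\otimes K)=0$ for all $F\in\kb$ and $i<0$. This holds for $P$, because Serre duality gives $\hom^i(P,F\otimes K)\leq\hom^i(P_0,F)$. Hence $\Hom(P,Q[-d])=0$, which is absurd.
\end{proof}

\subsection{Representability}

The next proposition is the main use of the ample chain. It fails for nilpotent preprojective modules, where injective hulls of simple modules give counterexamples.

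\begin{prop}\label{prop:rep}
Let $K/\CC$ be a field and $M\in\hT_K$. Suppose that $M=M_{\leq b}$ for some $b$ and that $\Hom^*(F,M)$ is finite-dimensional for each $F\in\T$. Then $M\in\T_K$.
\end{prop}

\begin{proof}
i) \emph{Each $M_{>a_j}$ is compact.} By descending induction it suffices to assume $M=M_{\leq a_{j+1}}$ and to show that $M'=M_{>a_j}$ is compact.

Use the heart $\ka=\kp(a_{j+1}-1,a_{j+1}]$, which contains $G_j[-1]$. The object $M'$ is the directed union of the images $Q$ of morphisms $F\otimes K\to M'$ with $F\in\kp(a_j,a_{j+1}]$. By Lemmas \ref{lem:special} and \ref{lem:anyfield}, such a $Q$ is compact and, after descent to a finitely generated field, specializes to an object of $\kp(a_j,a_{j+1}]$. So $\Hom^i(G_j,Q)=0$ for $i\neq1,2$, and (\ref{eq:ample}) gives
\[
c\,|Z(Q)|\leq\hom^1(G_j,Q)\leq\hom^1(G_j,M')\leq\hom^1(G_j,M).
\]
The second inequality holds because $G_j[-1]\in\ka$, and the third because $\Hom(G_j,M_{\leq a_j})=0$. Thus $Z(Q)$ takes only finitely many values. A proper inclusion $Q\subset Q'$ has $Z(Q)\neq Z(Q')$. Hence $M'$ is one of the $Q$.

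\smallskip

ii) \emph{If $\Hom^1(G_j,M)=0$, then $\Hom^1(G_j,M_{<\psi_j})=0$.} Write $G=G_j$ and $\psi=\psi_j$. By (\ref{eq:range}) we have $\Hom^0(G,M_{<\psi})=0$ and $\Hom^2(G,M_{>\psi})=0$. So $\Hom^1(G,M_{\geq\psi})$ injects into $\Hom^1(G,M)$ and surjects onto $\Hom^1(G,M_\psi)$. The latter group therefore vanishes. (This is the mechanism behind Mukai's lemma, cf.\ \cite[Sect.\ 2.2]{HMS}.)

Next we show that $\Hom^2(G,M_\psi)=0$. A class in this group comes from some $e\in\Hom^2(G,F)$ by a morphism $F\to M_\psi$ with $F\in\kp(\psi)$. As $v(G)^2>0$, Lemma \ref{lem:formal} provides an iterated self-extension $\widetilde G$ of $G$ which is longer than $F$ and has a unique maximal subobject $G'$. No morphism $F\to\widetilde G$ is surjective, so $\Hom(F,\widetilde G)\to\Hom(F,G)$ is zero. By Serre duality, $\Hom^2(G,F)\to\Hom^2(\widetilde G,F)$ is zero as well. Hence $e$ factors as $G\to G'[1]\to F[2]$. Since $\Hom^1(G',M_\psi)=0$, the image of $e$ vanishes.

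It follows that $\Hom^2(G,M_{\geq\psi})=0$, and the assertion results from the exact sequence
\[
\Hom^1(G,M)\to\Hom^1(G,M_{<\psi})\to\Hom^2(G,M_{\geq\psi}).
\]

\smallskip

iii) The chain is periodic up to shift, so $\Hom^1(G_j,M)=0$ for $j\ll0$. For such $j$ put $Q=M_{(a_j,\psi_j)}$. The group $\Hom^1(G_j,Q)$ injects into $\Hom^1(G_j,M_{<\psi_j})$ and so vanishes.

By i), the object $M_{(a_j,\psi_j]}$ is compact. In the heart given by $\kp(\psi_j-1,\psi_j]$ it is therefore a quotient of some $F\otimes K$ with $F\in\kp(a_j,\psi_j]$, and so is its quotient $Q$. If $Q\neq0$, we get $\hom^1(G_j,Q)\geq c|Z(Q)|>0$ as in i). Thus $Q=0$ and, in particular, $M_{(a_j,a_{j+1}]}=0$.

So $M_{\leq a_j}$ is independent of $j\ll0$. It then receives no non-zero morphism from any object of $\T$ and must be zero. By i), $M$ is compact.
\end{proof}

\begin{cor}\label{cor:DVR}
Let $O=K'[[t]]$ for a field $K'/\CC$, and let $M\in\hT_O$. Suppose that $M=M_{\leq b}$ for some $b$ and that $\RHom(F,M)$ is perfect over $O$ for each $F\in\T$. Then $M\in\T_O$.
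\end{cor}

\begin{proof}
The generic fibre of $M$ is compact. By the Thomason--Neeman localization theorem, there is a morphism $P\to M\oplus M[1]$ with $P\in\T_O$ whose cone $C$ has zero generic fibre. The modules $\Hom^*(F,C)$ have finite length, so $C$ is compact in $\hT_{K'}$ by the proposition. Then $C$ is compact over $K'[t]$, being the cone of an endomorphism of $C\otimes_{K'}K'[t]$. Since $C$ is $t$-power torsion, $C\cong C\otimes_{K'[t]}O$ is compact over $O$.
\end{proof}

\subsection{Versal families}

\begin{definition}\label{def:versal}
A \emph{versal family of type $m\geq1$} is an object $\ke\in\T\otimes\Perf(B)$, with $B$ a smooth connected projective variety, whose fibres $E_y$ over a dense open subset $U\subset B$ satisfy:

a) $\hom^i(E_y,E_y)=1,2m,1$ for $i=0,1,2$, and the Kodaira--Spencer map $\kappa_y:T_yB\to\Hom^1(E_y,E_y)$ is surjective.

b) For $x,y\in U$ one has $\Hom^i(E_x,E_y)=0$ for $i<0$, and every non-zero morphism $E_x\to E_y$ is an isomorphism.
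\end{definition}

\begin{prop}\label{prop:versal}
There exists a versal family.
\end{prop}

\begin{proof}
Let $E$ be stable with $\hom^1(E,E)=2m>0$, e.g.\ $E=G_0$. It is a simple object of $\ka=\kp(\phi(E)-1,\phi(E)]$. Let $R=\CC[[t_1,\dots,t_{2m}]]$ and let $\widehat E\in\hT_R$ be the inverse limit of the deformation in Lemma \ref{lem:formal}. For $F\in\T$ the complex $\RHom(F,\widehat E)$ is perfect over $R$, with special fibre $\RHom(F,E)$. In particular $\widehat E=\widehat E_{\leq\phi(E)}$, and the same holds after any base change.

Blow up the closed point of $\mathrm{Spec}(R)$ and complete at the generic point of the exceptional divisor. This gives an injective local homomorphism $R\to O=K'[[t]]$ with $K'/\CC$ finitely generated. Let $K$ be the fraction field of $O$. By Corollary \ref{cor:DVR}, the object $E_O=\widehat E\otimes_RO$ is compact. Its special fibre is $E\otimes K'$. Its generic fibre $E_K$ lies in $\ka_K$ by Lemma \ref{lem:anyfield}, ii).

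\smallskip

i) \emph{$E_K$ is simple in $\ka_K$.} We must show that any non-zero $f:F\otimes K\to E_K$ with $F\in\ka$ is surjective. After scaling, $f$ extends to a morphism $F\otimes O\to E_O$ which is non-zero on the special fibre. There it is surjective, since $E\otimes K'$ is simple. Let $P$ be its cone shifted by $-1$. The special fibre of $P$ lies in $\ka_{K'}$ and so specializes to an object of $\ka$. By semicontinuity and Lemma \ref{lem:anyfield}, ii), the generic fibre of $P$ lies in $\ka_K$. Thus $f$ is surjective.

The valuation extends to any finitely generated extension of $K$ as a discrete valuation with finitely generated residue field. By the same argument, $E_K$ remains simple over such extensions. Hence $\End(E_K)=K$, and $\hom^i(E_K,E_K)=\hom^i(E,E)$ for all $i$.

\smallskip

ii) It follows that $\Hom^1(E_O,E_O)$ is free and commutes with base change. The Kodaira--Spencer classes of $\widehat E$ along the derivations $\partial/\partial t_i$ reduce to a basis of $\Hom^1(E,E)$. So they form a basis of $\Hom^1(E_K,E_K)$.

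Now $E_K$ descends to an object $E_L\in\ka_L$ over a finitely generated subfield $L\subset K$. Extend the $\partial/\partial t_i$ to $K$ and restrict them to $L$. This shows that the Kodaira--Spencer map $\mathrm{Der}_\CC(L)\to\Hom^1(E_L,E_L)$ is surjective.

\smallskip

iii) Let $B$ be a smooth projective model of $L$. Write $E_L$ as a quotient of some $F\otimes L$ and let $\ke$ be the image of $F\otimes\ko_B$ in it. By Lemma \ref{lem:coherent} it is compact over each affine open subset, so $\ke\in\T\otimes\Perf(B)$. Condition a) holds on a dense open subset.

Consider the points of the scheme $B\times B$ at which the two fibres have no morphisms of negative degree and, in degree zero, either have no morphisms in either direction or have two with non-zero composition. This set is constructible. By i), it contains every point lying over the generic point of both factors. So it contains $U\times U$ for some dense open $U$, which gives b).
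\end{proof}

\section{Smoothness}\label{sect:smooth}

Fix a versal family $\ke$ of type $m$ over $B$ and consider the functor
\[
\Psi=\RHom(\ke,-):\T\to\Perf(B).
\]
We use it to factor an automorphism of the diagonal bimodule $\Delta$ of $\T$ through a perfect bimodule.

\subsection{Natural transformations}

Consider the bimodule
\[
D(F',F)=\mathrm R\Gamma\bigl(B,\RHom(\ke,F)\otimes\RHom(F',\ke)\bigr).
\]
It is perfect, because $\ke$ lies in the thick subcategory generated by objects $A\boxtimes V$ and $B$ is projective. By Serre duality $D(F',F)[2]\cong\RHom_B(\Psi F',\Psi F)$. So the action of $\Psi$ on morphisms, followed by composition, gives maps of bimodules
\[
\Delta\to D[2]\to\Delta\otimes\mathrm R\Gamma(B,\ko_B)[2].
\]
Applying a linear form $\lambda$ on $H^k(B,\ko_B)$, we obtain a class $z^\lambda\in\HH^{2-k}(\T)$ that factors through $D[2]$. The duality between $\RHom(\ke,F)$ and $\RHom(F,\ke)$ is given by composition and the trace of $\T$. Hence
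\begin{equation}\label{eq:cardy}
\tr(z^\lambda_F\circ e)=\pm\lambda\bigl(\tr\,\Psi(e)\bigr)\qquad\text{for }e\in\Hom^k(F,F).
\end{equation}

If $\End(F)=\CC$, let $\eta_F\in\Hom^2(F,F)$ be the class of trace one. By (\ref{eq:cardy}) and Remark \ref{rem:connected}, the class
\[
\theta:=\tr\,\Psi(\eta_F)\in H^2(B,\ko_B)
\]
is independent of $F$ up to sign. Also by (\ref{eq:cardy}), the map $\tr\,\Psi:\Hom^1(F,F)\to H^1(B,\ko_B)$ has rank at most
\[
q:=\dim\HH^1(\T).
\]
At this point $q$ could be infinite.

\subsection{Chern classes}

We need the following result of Markman \cite[Lemma 4]{Ma}.

\begin{lem}\label{lem:markman}
Let $W=[V_0\to V_1\to V_2]$ be a complex of vector bundles on a smooth variety such that $-W=V_1-V_0-V_2$ has rank $2m-2\geq0$. Suppose that the first map is injective, and that the cokernels of the second map and of the dual of the first are line bundles on a smooth subvariety $Y$ of pure codimension $2m$. Then $c_{2m-1}(-W)=0$ and $c_{2m}(-W)=[Y]$.\qed
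\end{lem}

\begin{prop}\label{prop:theta}
One has $\theta\neq0$. Moreover, $\theta^j\neq0$ for some $j\geq m-q/2$.
\end{prop}

\begin{proof}
i) Let $W$ be the perfect complex on $B\times B$ with fibres $\RHom(E_x,E_y)$, and let $Y\subset U\times U$ be the locus where $E_x\cong E_y$. On $U\times U$ the complex has amplitude $[0,2]$, and off $Y$ it is a vector bundle in degree one.

Near a point of $Y$ it has the form $\ko\to\ko^{2m}\to\ko$. The derivatives of both maps at this point are given by $\kappa_y-\kappa_x$, which is surjective. So both maps cut out $Y$ as a smooth subvariety of codimension $2m$, with tangent space $\ker(\kappa_y-\kappa_x)$. Thus Lemma \ref{lem:markman} applies on $U\times U$.

\smallskip

ii) Let $\pr$ be the projection of $H^*(B\times B,\CC)$ onto $\bigoplus H^{0,k}(B)\otimes H^{l,0}(B)$. It is a ring homomorphism. A class that vanishes on $U\times U$ is a sum of Gysin images from varieties $X\times B$ and $B\times X$, with $X$ smooth projective of smaller dimension than $B$, see \cite[Cor.\ 8.2.8]{De}. Such a class is killed by $\pr$. Hence
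\[
\pr\,c_{2m-1}(-W)=0\qquad\text{and}\qquad\pr\,c_{2m}(-W)=\pr\,[\overline Y].
\]

The last class is non-zero. To see this, consider Mukai's two-form $\tau_y(s,s')=\tr(\kappa_y(s)\kappa_y(s'))$. It is regular on $B$, has rank $2m$ on $U$, and its two pull-backs to $Y$ coincide. Let $h$ be a K\"ahler form and $e=\dim B-2m$. Then
\[
\int_{\overline Y}p_1^*(\tau^mh^e)\wedge p_2^*(\overline\tau^mh^e)\neq0,
\]
since the integrand is a volume form on $Y$. This integral depends only on the component of $[\overline Y]$ in $H^{0,2m}(B)\otimes H^{2m,0}(B)$.

\smallskip

iii) Put $\alpha_k=\pr\,\mathrm{ch}_k(W)\in H^k(B,\ko_B)\otimes H^0(B,\Omega^k_B)$. We compute it from the Atiyah class of $W$. On $B\times\{y\}$ we have $W=\Psi(E_y)$, and the contraction of the Atiyah class with $s\in T_yB$ is $\Psi(\kappa_y(s))$. So the value of $\alpha_k$ on $s_1,\dots,s_k\in T_yB$ is, up to a universal constant, the alternation of
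\[
\tr\,\Psi\bigl(\kappa_y(s_1)\circ\cdots\circ\kappa_y(s_k)\bigr).
\]
Taking $y\in U$, we find that $\alpha_k=0$ for $k\geq3$, that $\alpha_2$ is a multiple of $\theta\otimes\tau$, and that $\alpha_1^l=0$ for $l>q$. Consequently
\[
\pr\,c(-W)=\exp(-\alpha_1+\alpha_2).
\]
If $\theta=0$, then ii) gives $\alpha_1^{2m-1}=0$ and $\alpha_1^{2m}\neq0$, which is absurd. In any case $\alpha_1^{2m-2j}\alpha_2^j\neq0$ for some $j$. Then $2m-2j\leq q$ and $\theta^j\neq0$.
\end{proof}

\begin{thm}\label{thm:smooth}
Let $\T$ be a K3 category with a stability condition $\sigma$ that has an ample chain. Then $\T$ is smooth. For every stability condition in the connected component of $\sigma$, the semistable objects of a given class and phase form an open substack of the stack of all objects, and this substack has a proper good moduli space.
\end{thm}

\begin{proof}
Take the family of Proposition \ref{prop:versal} and choose $\lambda$ with $\lambda(\theta)\neq0$. By (\ref{eq:cardy}) and Remark \ref{rem:connected}, the class $z^\lambda\in\HH^0(\T)$ acts invertibly on every object. So it is an automorphism of $\Delta$. It factors through $D[2]$, and therefore $\Delta$ is perfect.

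Halpern-Leistner and Robotis \cite[Thm.\ 2.35]{HR} prove the second assertion for any numerical stability condition on a smooth and proper dg category that satisfies the bound of Proposition \ref{prop:mass}. That bound holds on the whole component, because the mass functions of two of its points differ by a bounded factor \cite[Sect.\ 8]{B2}.
\end{proof}

In particular, $q$ is finite. It depends only on $\T$, which makes the following bound useful for large $m$.

\begin{cor}\label{cor:rank}
Let $\ke$ be a versal family of type $m$. Let $F\in\T$ satisfy $\End(F)=\CC$ and $\Hom^4(F,F)=0$. If $\Psi(F)[1]$ is a vector bundle of rank $r$, then $r\geq m-q/2$.
\end{cor}

\begin{proof}
Put $V=\Psi(F)[1]$ and $\xi=\Psi(\eta_F)\in H^2(B,\mathcal End(V))$. Then $\xi^2=0$ and $\tr\,\xi=\pm\theta$. Represent $\xi$ by a Dolbeault form. Locally this is an $r\times r$ matrix with commuting entries. Since $\Lambda^{r+1}V=0$, Newton's identities express $(\tr\,\xi)^{r+1}$ as an element of the ideal generated by the $\tr(\xi^k)$ with $k\geq2$. Hence $\theta^{r+1}=0$, and Proposition \ref{prop:theta} applies.
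\end{proof}

\section{Isotropic classes}\label{sect:points}

From now on $\kn$ has signature $(2,n)$ and $\pi(\Sigma)\subset P(\T)$. By Corollary \ref{cor:chain}, the results of Section \ref{sect:smooth} are available. We fix a primitive isotropic class $w\in\kn$ and look for objects that play the role of points.

\subsection{Moduli spaces}\label{sect:moduli}

Let $\sigma\in\Sigma$ and $v\in\Eff$ with $v^2=2m-2\geq0$. Suppose that all $\sigma$-semistable objects of class $v$ are stable, and fix their phase. By Theorem \ref{thm:smooth} and Lemma \ref{lem:formal}, they form a $\mathbb G_m$-gerbe over a non-empty smooth proper algebraic space of dimension $2m$. Let $M(v)$ be a connected component of it.

There is a generically finite surjection $B\to M(v)$ from a smooth projective variety on which the gerbe is trivial. Indeed, the gerbe splits over a finite extension of the function field, and $H^2(B,\mathbb G_m)$ injects into the Brauer group of $\CC(B)$. We obtain a versal family of type $m$, \emph{all} of whose fibres are stable. Let $\Psi$ be the associated functor.

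\begin{lem}\label{lem:poly}
The number $\int_Bc_{2m}(-\Psi(F))$ is a polynomial of degree at most $2m$ in $v(F)$. This polynomial does not vanish at $v$.
\end{lem}

\begin{proof}
The functor $\Psi$ has a left adjoint, so $\chi(V,\Psi(F))$ depends only on $v(F)$ for each $V\in\Perf(B)$. By Riemann--Roch, $\mathrm{ch}\,\Psi(F)$ modulo numerical equivalence is a linear function of $v(F)$. This gives the first assertion. If $F$ is a general point of $M(v)$, then Lemma \ref{lem:markman} applies to $\Psi(F)$, with $Y$ the fibre of $B\to M(v)$ over $F$. So the value at $v$ is the degree of this map.
\end{proof}

\subsection{Existence of semi-rigid objects}

\begin{prop}\label{prop:points}
Some positive multiple of $w$ lies in $\Eff$.
\end{prop}

\begin{proof}
Suppose that $\Eff\cap\QQ w=\emptyset$. We move to the large volume limit defined by $w$.

\smallskip

i) The lattice $\Lambda=w^\perp/\ZZ w$ has signature $(1,n-1)$. Write $\kn\otimes\QQ=\QQ\oplus(\Lambda\otimes\QQ)\oplus\QQ$ in such a way that $w=(0,0,1)$ and $(r,c,s)^2=c^2-2rs$. Then $r$ is integral on $\kn$. Choose $\omega\in\Lambda\otimes\RR$ with $\omega^2=1$ for which $d(c):=\omega\cdot c$ is injective on $\Lambda$. For $\beta\in\Lambda\otimes\RR$ and $t\geq3$ put $Z_t=\langle\exp(\beta+it\omega),-\rangle$. We claim that
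\begin{equation}\label{eq:large}
|Z_t(u)|\geq t^2/4\qquad\text{for }u=(r,c,s)\in\kn\text{ with }r\neq0,\ u^2\geq-2.
\end{equation}
Applying the isometry $\exp(-\beta)$, we may assume that $\beta=0$, and also that $r\geq1$. Since $c^2\leq d^2$, we have
\[
\mathrm{Im}\,Z_t(u)=td\qquad\text{and}\qquad\mathrm{Re}\,Z_t(u)\geq(r^2t^2-d^2-2)/2r.
\]
The first formula gives (\ref{eq:large}) if $|d|\geq rt/2$, and the second does otherwise.

In particular, $Z_t$ vanishes on no root. For the right sign of $\omega$ it is thus the central charge of some $\sigma_t\in\Sigma$. Let $\ka_t=\kp_t(0,1]$, and let $\Eff^+$ be the set of classes $u=(0,c,s)\in\Eff$ with $d(u):=d(c)>0$. The phase of such a class is an increasing function of
\[
\nu(u)=(s-\beta\cdot c)/d(u).
\]

We record two facts.

\smallskip

(A) \emph{Only finitely many $c$ occur for classes in $\Eff^+$ with bounded $d$.} Indeed, such a class is a sum of classes on the same ray with $c^2\geq-2$, and $\omega^\perp$ is negative definite.

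\smallskip

(B) \emph{Fix $\beta$ and finitely many classes in $\Eff^+$, and let $t\gg0$. If $f$ is a morphism between $\sigma_t$-semistable objects of these classes in $\ka_t$, then all stable factors of its kernel, image and cokernel have classes in $\Eff^+$.} Indeed, the two objects have mass $O(t)$. By subadditivity the same holds for the cone of $f$, hence for kernel and cokernel, and then for the image. By (\ref{eq:large}), all their stable factors have $r=0$. They have $d\geq0$, and $d=0$ is excluded because $\Eff\cap\QQ w=\emptyset$.

\smallskip

ii) \emph{Suppose that some $c$ occurs for infinitely many classes in $\Eff^+$.} By (A) we can choose such a $c$ with $d(c)$ minimal, and there are only finitely many classes in $\Eff^+$ with smaller $d$. So infinitely many classes $(0,c,s)\in\Eff^+$ are not sums of two or more classes in $\Eff^+$. They are classes of stable objects, so $c^2=2m-2$ with $m\geq0$. Choose distinct ones $v_0,\dots,v_{2m+1}$. They lie on a line.

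Take $\beta=0$ and $t\gg0$. By (B), all semistable objects $F_i\in\ka_t$ of class $v_i$ are stable, and any non-zero morphism between two of them is an isomorphism. So for $i>0$ the space $\Hom^*(F_0,F_i)$ is concentrated in degree one, where it has dimension $2m-2$. In particular $m\geq1$.

Now apply Section \ref{sect:moduli} to $v_0$. For $i>0$ the complex $\Psi(F_i)[1]$ is a vector bundle of rank $2m-2$. Hence the polynomial of Lemma \ref{lem:poly} vanishes at $v_1,\dots,v_{2m+1}$. It then vanishes on the whole line, including $v_0$. This is a contradiction.

\smallskip

iii) \emph{Suppose that each $c$ occurs for only finitely many classes in $\Eff^+$.} Fix $c_0\in\Lambda$ with $c_0^2>0$ and $d(c_0)>0$. Let $\Gamma$ be the semigroup generated by the classes in $\Eff^+$ with $c\in\QQ c_0$. By Proposition \ref{prop:positive} it meets the ray through $(0,c_0,s)$ for every $s\in\QQ$, so it is not finitely generated. Its indecomposable elements lie in $\Eff^+$ and generate it. Hence $d$ is unbounded on them.

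Fix an indecomposable $x\in\Gamma$. For $v\in\Gamma$ the number $\langle x,v\rangle$ is linear in $d(v)$, while $v^2$ is quadratic. So there is an indecomposable $v$ with
\begin{equation}\label{eq:big}
d(v)>d(x)\qquad\text{and}\qquad\langle x,v\rangle<(v^2+2-q)/2.
\end{equation}
Choose $\beta\in c_0^\perp$ with $\beta\cdot c\neq0$ for all $c\in\Lambda\setminus\QQ c_0$. There are finitely many $u=(0,c,s)\in\Eff^+$ with $d(u)\leq d(v)$. After multiplying $\beta$ by a large number, each of them satisfies
\[
\beta\cdot c>0\ \Rightarrow\ \nu(u)<\nu(x),\nu(v)\qquad\text{and}\qquad\beta\cdot c<0\ \Rightarrow\ \nu(u)>\nu(x),\nu(v).
\]

Let $t\gg0$, and let $E,F\in\ka_t$ be semistable of classes $v$ and $x$. By (B), their stable factors have classes in $\Eff^+$, and these have $\beta\cdot c=0$. So they lie in $\Gamma$, and $E$ and $F$ are stable.

Suppose there is a non-zero morphism between $E$ and $F$, in either direction, with image $I$. For the stable factors of $I$, the value of $\nu$ lies between $\nu(x)$ and $\nu(v)$. Hence $v(I)\in\Gamma$. Let $J$ be the kernel of $E\to I$, respectively the cokernel of $I\to E$. Its stable factors all have $\nu\leq\nu(v)$, respectively all have $\nu\geq\nu(v)$. So their values of $\beta\cdot c$ are all $\geq0$ or all $\leq0$. These values sum to zero and therefore vanish. Since $v=v(I)+v(J)$ is indecomposable, $J=0$. Then $d(v)=d(I)\leq d(x)$, contrary to (\ref{eq:big}).

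Thus $\Hom^*(E,F)$ is concentrated in degree one for all such $E$. For the family of Section \ref{sect:moduli} attached to $v$, the complex $\Psi(F)[1]$ is then a vector bundle of rank $\langle x,v\rangle$. By (\ref{eq:big}), this contradicts Corollary \ref{cor:rank}.
\end{proof}

\subsection{The surface}

\begin{thm}\label{thm:main}
Let $\T$ be a K3 category such that $\kn(\T)$ has signature $(2,n)$ and $\pi(\Sigma)\subset P(\T)$ for a connected component $\Sigma\subset\Stab(\T)$. Then $\T$ is smooth. If $\kn(\T)$ is isotropic, in particular if $n\geq3$, then $\T\cong\Db(S,\alpha)$ for a twisted projective K3 or abelian surface $(S,\alpha)$. In all cases $n\leq20$.
\end{thm}

\begin{proof}
Smoothness follows from Corollary \ref{cor:chain} and Theorem \ref{thm:smooth}. For $n\geq3$ the lattice is isotropic by Meyer's theorem.

Let $w$ be a primitive isotropic class. By Proposition \ref{prop:points}, there is a smallest positive multiple $v$ of $w$ in $\Eff$. For generic $\sigma\in\Sigma$ all semistable objects of class $v$ are stable. The space $S=M(v)$ is smooth and proper of dimension two, and hence a projective surface. Mukai's two-form trivializes its canonical bundle, so $S$ is a K3 or abelian surface.

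The rest is the argument of \cite{Mu,B3}. The twisted universal family defines a functor $\Phi:\Db(S,\alpha)\to\T$, which has both adjoints. The complex $W$ from the proof of Proposition \ref{prop:theta}, now twisted, vanishes off the diagonal of $S\times S$ and is locally its Koszul complex. So the kernel of $\Phi^{\rm R}\circ\Phi$ is a line bundle on the diagonal. The unit of adjunction is non-zero at every point and hence an isomorphism. Thus $\Phi$ is fully faithful with admissible image.

By Serre duality, the left and right orthogonals of the image coincide. By Remark \ref{rem:connected} they vanish, and $\Phi$ is an equivalence. Finally, $n$ is the Picard number of $S$, which is at most $20$.
\end{proof}

\begin{thebibliography}{HMS}

\bibitem[AP]{AP} D.\ Abramovich, A.\ Polishchuk, \emph{Sheaves of $t$-structures and valuative criteria for stable complexes}, J.\ reine angew.\ Math.\ 590 (2006), 89--130.

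\bibitem[BB]{BB} A.\ Bayer, T.\ Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank 1}, Duke Math.\ J.\ 166 (2017), 75--124.

\bibitem[BL+]{BL} A.\ Bayer, M.\ Lahoz, E.\ Macr\`i, H.\ Nuer, A.\ Perry, P.\ Stellari, \emph{Stability conditions in families}, Publ.\ Math.\ IH\'ES 133 (2021), 157--325.

\bibitem[BM]{BM} A.\ Bayer, E.\ Macr\`i, \emph{The space of stability conditions on the local projective plane}, Duke Math.\ J.\ 160 (2011), 263--322.

\bibitem[B1]{B3} T.\ Bridgeland, \emph{Equivalences of triangulated categories and Fourier--Mukai transforms}, Bull.\ London Math.\ Soc.\ 31 (1999), 25--34.

\bibitem[B2]{B2} T.\ Bridgeland, \emph{Stability conditions on triangulated categories}, Ann.\ of Math.\ 166 (2007), 317--345.

\bibitem[B3]{B} T.\ Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math.\ J.\ 141 (2008), 241--291.

\bibitem[Da]{Da} B.\ Davison, \emph{Purity and 2-Calabi--Yau categories}, arXiv:2106.07692.

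\bibitem[De]{De} P.\ Deligne, \emph{Th\'eorie de Hodge III}, Publ.\ Math.\ IH\'ES 44 (1974), 5--77.

\bibitem[Ga]{Ga} S.\ Ganatra, \emph{Automatically generating Fukaya categories and computing quantum cohomology}, arXiv:1605.07702.

\bibitem[HR]{HR} D.\ Halpern-Leistner, A.-A.\ Robotis, \emph{The space of augmented stability conditions}, arXiv:2501.00710.

\bibitem[HMS]{HMS} D.\ Huybrechts, E.\ Macr\`i, P.\ Stellari, \emph{Stability conditions for generic K3 categories}, Compos.\ Math.\ 144 (2008), 134--162.

\bibitem[Ik]{Ik} A.\ Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math.\ J.\ 244 (2021), 136--157.

\bibitem[Ma]{Ma} E.\ Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J.\ reine angew.\ Math.\ 544 (2002), 61--82.

\bibitem[Mu]{Mu} S.\ Mukai, \emph{On the moduli space of bundles on K3 surfaces I}, in: Vector bundles on algebraic varieties (Bombay, 1984), 341--413.

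\bibitem[To]{To} Y.\ Toda, \emph{Moduli stacks and invariants of semistable objects on K3 surfaces}, Adv.\ Math.\ 217 (2008), 2736--2781.

\bibitem[vR]{vR} A.-C.\ van Roosmalen, \emph{Abelian 1-Calabi--Yau categories}, Int.\ Math.\ Res.\ Not.\ (2008), arXiv:math/0703457.

\end{thebibliography}

\end{document}
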